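\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Lag}{\operatorname{Lag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Xb}{\overline X}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Measure rigidity on algebraic families]{Isoperiodic forms with real periods: measure rigidity on arbitrary algebraic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

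\begin{document}

\begin{abstract}
Forms with two simple poles and real periods define an isoperiodic foliation on $\mathcal M_{g,2}$. We classify its invariant measures in restriction to any algebraic subvariety of dimension greater than $g$ through a very general point. On a Zariski open subset they are combinations of Lebesgue measure and of algebraic leaves. The same holds for the Betti foliation of a non-torsion section of any family of abelian varieties with Zariski dense monodromy, provided the pair has more than $g$ moduli. In particular all these foliations are ergodic. Their non-dense leaves fill a set of Hausdorff codimension at least two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
A curve with two marked points carries a unique meromorphic form with simple poles at these points, peripheral periods $\pm1$, and real periods. Keeping the periods constant defines a foliation of $\mathcal M_{g,2}$ with complex leaves of codimension $g$. Calsamiglia and Deroin \cite{CD} proved that it is ergodic and found the closures of its leaves, as part of their study of forms with two simple poles. They show that the fibers of the period map are connected, and then transfer to the foliation the dynamics of $\Sp(2g,\Z)$. For more poles see \cite{ACD}. For holomorphic forms and their strata see \cite{McM,CDF,Ham,CW,Win}.

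These works concern entire moduli spaces or strata, where surgeries and degenerations are available. The applications to the geometry of $\mathcal M_g$, initiated by Grushevsky and Krichever \cite{GK}, use the \emph{restriction} of the foliation to a subvariety about which almost nothing is known. Such a subvariety is not stable under surgeries, and it may have no boundary at all.

The same situation occurs in Diophantine geometry. The real periods above are the Betti coordinates of the difference of the marked points in the Jacobian, and every section of a family of abelian varieties defines in this way a \emph{Betti foliation} on the base. Its dimension has been computed \cite{ACZ,Gao}. Its dynamics is understood when it is the suspension of a linear action on a torus. In that case invariant measures were classified by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and by Benoist and Quint \cite{BQ}, and invariant sets enter the proof of the geometric Bogomolov conjecture \cite{CGHX}. The non-linear rigidity theorems of \cite{BRH,BEFR} also concern group actions. A general Betti foliation is singular, lives on an open variety, and is not given by a group action. To our knowledge, even the existence of one dense leaf was not known for it.

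In this paper we classify the invariant measures of these foliations, assuming only that the monodromy is Zariski dense and that there are enough moduli. The proof rests on pluripotential theory and functional transcendence. It uses neither the connectedness of period fibers nor homogeneous dynamics.

\subsection{Statement of results}
Let $X$ be a smooth connected quasi-projective complex variety of dimension $n$, and $A\to X$ a polarized abelian scheme of relative dimension $g\geq1$. In order to allow arbitrary real peripheral periods, we consider real combinations of sections,
\[\sigma=\sum\alpha_i\sigma_i\in A(X)\otimes_\Z\R .\]
Locally, a flat symplectic basis identifies $H_1(A_x,\R)$ with $H=\R^{2g}$ and gives a period matrix $\tau(x)$. Logarithms $z_i(x)\in\C^g$ of the $\sigma_i$ give a holomorphic map $z=\sum\alpha_iz_i$. The \emph{Betti map} $\beta=(\beta_1,\beta_2)$, with values in $H$, is defined by
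\[z=\beta_1+\tau\beta_2 .\]
It is well defined up to affine symplectic transformations, and its fibers are complex analytic. For an open set $U\subset X$, let $U^\reg$ be the subset where $\beta$ is a submersion. The fibers of $\beta$ define the Betti foliation on $U^\reg$. Its leaves have complex dimension $d=n-g$.

\begin{definition}\label{d:full}
The pair $(A,\sigma)$ is \emph{full} if
\begin{itemize}
\item[(a)] the monodromy group of $A$ is Zariski dense in $\Sp(H)$;
\item[(b)] $\sigma\neq0$ in $A(X)\otimes\R$;
\item[(c)] the generic rank of the holomorphic map $(\tau,z)$ is greater than $g$.
\end{itemize}
\end{definition}

A \emph{flow box} is a relatively compact chart $V\times(\text{ball})$ of $U^\reg$, with $V\subset H$, in which $\beta$ is the first projection. Its fibers $P_b$, $b\in V$, are the \emph{plaques}. The changes of Betti coordinates between overlapping boxes are the \emph{holonomy maps}. They are restrictions of affine maps.

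\begin{definition}
Let $U\subset X$ be Zariski open. An \emph{invariant measure} on $U$ is a collection of finite measures $\mu$ on the transversals $V$ of the flow boxes, preserved by the holonomy maps, whose current $T=\int[P_b]\,d\mu(b)$ has finite volume:
\[\vol(\mu)=\int_{U^\reg}T\wedge\kappa^d<\infty .\]
Here $\kappa$ is a K\"ahler form on a smooth projective compactification of $U$. Finiteness does not depend on these choices (\S\ref{ss:tools}).
\end{definition}

There are two basic examples. One is the Lebesgue measure $m$ of $H$. The other is the counting measure $\delta_L$ of an \emph{algebraic leaf} $L$, that is, a leaf whose Zariski closure has dimension $d$. Our main result says that there is nothing else.

\begin{theorem}\label{t:main}
Let $(A,\sigma)$ be full. There is a dense Zariski open subset $U\subset X$ such that $U^\reg$ is connected and dense, and every invariant measure on $U$ is of the form
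\[c\,m+\sum_i c_i\,\delta_{L_i},\qquad c,\ c_i\geq0,\]
for countably many algebraic leaves $L_i$. If $\sigma\in A(X)$, the algebraic leaves are the traces on $U^\reg$ of the irreducible components of the loci where $\sigma$ is torsion.
\end{theorem}

In the next three statements, $(A,\sigma)$ and $U$ are as in Theorem \ref{t:main}.

\begin{corollary}\label{c:ergodic}
The Betti foliation is ergodic for Lebesgue measure. Almost every leaf is dense in $X$.
\end{corollary}

Equidistribution theorems are known for entire Hodge loci \cite{TT} and for Galois orbits of small points \cite{YZ}. We obtain a statement on individual irreducible components.

\begin{theorem}\label{t:limits}
If $L_j\subset U^\reg$ are distinct algebraic leaves, every weak limit of $\delta_{L_j}/\vol(\delta_{L_j})$ is a multiple of $m$.
\end{theorem}

\begin{theorem}\label{t:dense}
The union of the non-dense leaves of $U^\reg$ has Hausdorff dimension at most $2n-2$. If $d=1$, it is pluripolar.
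\end{theorem}

We return to meromorphic forms. Let $g\geq2$, and fix a non-zero vector $\alpha\in\R^k$ with $\sum\alpha_i=0$. Forms with at most simple poles, peripheral periods $\alpha_i$ and real periods define an isoperiodic foliation on $\mathcal M_{g,k}$.

\begin{corollary}\label{c:curves}
Let $X\subset\mathcal M_{g,k}$ be an irreducible subvariety containing a very general point. Suppose that $k=2$ and $\dim X>g$, or that the image of $X$ in $\mathcal M_g$ has dimension greater than $g$. Then the four statements above hold for the restriction of the isoperiodic foliation to $X$.
\end{corollary}

As usual, $X$ is replaced here by a smooth Zariski open subset of a finite cover carrying a family of curves.

\begin{remark}
We do not determine the closure of every leaf. We also do not exclude that, in Theorem \ref{t:limits}, some or all of the mass escapes from $U^\reg$. Forms with non-real periods are not treated.
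\end{remark}

\section{Strategy of the proof of Theorem \ref{t:main}}

The open set $U$ is provided by the Ax--Schanuel theorem, in the spirit of \cite{Gao}. On $U$, the period matrices along a leaf satisfy no polynomial relation of small degree (see the Appendix). Atoms of an invariant measure correspond to algebraic leaves. For a measure $\mu$ without atoms we proceed in three steps.

\textbf{1. There is no equivariant measure on the Grassmannians} (Section \ref{s:grass}). The logarithm of the Hodge volume of a flat subspace of $H$ is subharmonic along the leaves, as in Forni's work \cite{For}. Finite volume allows us to integrate by parts, so an equivariant choice of subspaces would make this function harmonic. That is impossible on $U$. We deduce a Liouville theorem for the semipositive form $\omega$ whose kernel is the foliation.

\textbf{2. The measure does not charge pluripolar sets} (Section \ref{s:polar}). A measure carried by a pluripolar set is close to a hyperplane at most scales. We derive this from the monotonicity formula, by an $L^2$ estimate modelled on that of Naber and Valtorta \cite{NV}. Averaging over scales, with weights inspired by Patterson's construction \cite{Pat}, produces a measure forbidden by Step 1.

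\textbf{3. A variational argument} (Section \ref{s:var}). We reduce to $d=1$ and solve the homogeneous Monge--Amp\`ere equation outside a thin tube around a transversal, with boundary value a small multiple of a test function $f$. The solution is subharmonic along leaves, which bounds its $\mu$-average from above in terms of $\int f\,d\mu$. Its Monge--Amp\`ere energy is harmonic, which bounds its Lebesgue average from below in terms of $\int f\,dm$. As the tube shrinks, the solution tends to a constant by Step 1, and both averages tend to this constant by Step 2. The perturbation is an analogue of the variational principle of Szpiro, Ullmo and Zhang \cite{SUZ}; compare \cite{BB}.

\section{Some preliminary tools}

From now on $(A,\sigma)$ is full. We abbreviate plurisubharmonic to psh, and normalize $dd^c\log|t|=\delta_0$ on $\C$. The letter $C$ denotes positive constants.

\subsection{Good open sets}
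The Siegel space is an open subset of the Grassmannian $\Lag$ of Lagrangian subspaces of $H_\C$. Each point of $\Lag$ defines a Hodge filtration $F^\bullet$ on $\bigwedge^kH_\C$. Fix $N_0=N_0(g)$ such that all the subvarieties $\{w\in F^p\}\subset\Lag$, for all $k$, $p$ and $w\in\bigwedge^kH_\C$, are cut out by sections of $\mathcal O(N_0)$. This is possible because the finitely many bundles $\bigwedge^kH_\C/F^p$ embed in sums of copies of $\mathcal O(N_0)$.

\begin{proposition}\label{p:good}
There are a smooth quasi-projective variety $Y\to X$, a proper subvariety $S\subset Y$, and a real analytic section $\iota:X\to Y$, holomorphic on the fibers of $\beta$, with $X\setminus X^\reg=\iota^{-1}(S)$. Moreover there is a dense Zariski open subset $U\subset X$ such that:
\begin{enumerate}
\item every irreducible component of a local fiber of $\beta$ in $U$ has dimension $d$ and meets $U^\reg$;
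\item if $P$ is a plaque in $U^\reg$, no non-zero section of $\mathcal O(N_0)$ on $\Lag$ vanishes on $\tau(P)$.
\end{enumerate}
\end{proposition}

The proof is in the Appendix. An affine open set with these two properties is called \emph{good}. Every non-empty affine Zariski open subset of a good set is good. We prove the theorems for any good $U$.

By (1), the real analytic set $U\setminus U^\reg$ meets each fiber of $\beta$ in real dimension at most $2d-2$. It therefore has real codimension at least two, and $U^\reg$ is connected and dense.

Let $\Xb$ be a smooth projective compactification of $U$, with K\"ahler form $\kappa$. Fix a quasi-psh function $\psi_\partial\leq0$ on $\Xb$, smooth on $U$, with logarithmic poles along $\Xb\setminus U$. Fix a similar function on $Y$ with poles along $S$, and let $\psi_S\leq0$ be its composition with $\iota$. On each compact subset of $U$ we have $dd^c\psi_S\geq-C\kappa$ along the leaves.

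\subsection{Pluripotential theory}\label{ss:tools}
We use the following facts.

\begin{itemize}
\item[(P1)] (Skoda--El Mir, \cite[III.2]{Dem}.) A closed positive current of finite mass on $U$ extends by zero to a closed positive current on $\Xb$.

\item[(P2)] The product over $U$ of a closed positive current on $\Xb$ with closed positive $(1,1)$-currents on $\Xb$, whose potentials are locally bounded on $U$, has finite mass. Indeed, after truncating the potentials the mass is bounded by a fixed intersection number. In particular, finiteness of the mass of a closed positive current does not depend on the compactification.

\item[(P3)] (\cite[Theorem 1.14]{BEGZ}.) Call a function \emph{tame} if it is bounded on $U$ and is a difference of quasi-psh functions on $\Xb$ that are locally bounded on $U$. If $u,v$ are tame and $\Theta$ is closed positive of bidimension $(1,1)$ on $\Xb$, then
\[\int_Uu\,dd^cv\wedge\Theta=\int_Uv\,dd^cu\wedge\Theta=-\int_Udu\wedge d^cv\wedge\Theta .\]

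\item[(P4)] (\cite{BT}.) If psh functions $u_j$ converge in $L^1_{\rm loc}$ to a psh function $u$, then $\limsup u_j=u$ outside a pluripolar set.

\item[(P5)] (A consequence of \cite[Lemma 4.3]{DDL}; see \cite{DX}.) Let $\theta_0$ be a smooth closed $(1,1)$-form on $\Xb$. If $\theta_0+dd^cu\geq0$ has positive non-pluripolar Monge--Amp\`ere mass, there are $c>0$ and a quasi-psh $v\leq u$ with $\theta_0+dd^cv\geq c\kappa$.
\end{itemize}

The last fact is needed only for Theorem \ref{t:dense}.

\subsection{The Betti form}
The vector $\zeta=d\beta_1+\tau\,d\beta_2=dz-d\tau\,\beta_2$ consists of $(1,0)$-forms. The \emph{Betti form}
\[\omega=d\beta_1^{\,t}\wedge d\beta_2=\tfrac i2\,\zeta^t\wedge(\operatorname{Im}\tau)^{-1}\bar\zeta\]
is a globally defined closed semipositive $(1,1)$-form with $\omega^{g+1}=0$; see \cite[\S2]{CGHX}. We normalize $m$ so that its current is $\omega^g$.

It is well known that $\omega$ has finite mass, and we recall why. By Cauchy--Schwarz it suffices to treat a single section. After shrinking $X$ to an affine open set, embed $A$ in $X\times\PP^N$ by a symmetric multiple of the polarization, lift the section to a regular map $s:X\to\C^{N+1}\setminus0$, and represent multiplication by $2$ by homogeneous quartics $\Phi_x$ with regular coefficients. Tate's limit $\lim4^{-k}\log|\Phi_x^{k}(s(x))|$ is a potential of a positive multiple of $\omega$. It is at most $C\log(2+|x|)$, so the mass is finite.

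Thus $\omega$ extends to $\Xb$ by (P1), and $m$ has finite volume by (P2). It also follows that every bounded $(\omega+C\kappa)$-psh function on $U$ is tame.

\subsection{Currents and cutoff functions}
Let $\mu$ be an invariant measure on $U$, with current $T$, and put $|T|=T\wedge\kappa^d$. We denote by $\nabla$ and $\Delta$ the gradient and the Laplacian along the leaves, for the metric $\kappa$.

\begin{lemma}\label{l:closed}
The extension of $T$ by zero is a closed positive current on $\Xb$, and $T\wedge\omega=0$ on $U$. A leaf carrying an atom of $\mu$ is algebraic.
\end{lemma}

\begin{proof}
Near a point of $U$, disintegrate $|T|$ along $\beta$. Almost every conditional current is a locally constant multiple of the integration current on $\beta^{-1}(b)\cap U^\reg$. By Proposition \ref{p:good}, each irreducible component of $\beta^{-1}(b)$ meets $U^\reg$ in the complement of a proper analytic subset, which is connected. The conditional current is therefore a combination of integration currents on these components, and it is closed. So $T$ is closed on $U$, and on $\Xb$ by (P1). The form $\omega$ vanishes on the leaves, whence $T\wedge\omega=0$.

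If a leaf $L$ carries an atom, then $\delta_L$ is an invariant measure. Its current is closed on $\Xb$ and has Lelong numbers at least $1$ on $L$. By Siu's theorem \cite[III.8]{Dem}, $L$ lies in a subvariety of dimension $d$.
\end{proof}

\begin{lemma}\label{l:cutoff}
There are smooth compactly supported functions $\chi_i:U^\reg\to[0,1]$ with $\chi_i\to1$ pointwise and $\int|\nabla\chi_i|^2\,d|T|\to0$.
\end{lemma}

\begin{proof}
Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Fix a smooth convex function $k$, constant on $(-\infty,-3]$, with $k(s)=s$ for $s\geq-1/2$ and $k''>0$ on $[-2,-1]$. For $\psi=\psi_\partial$ or $\psi_S$, the functions $\chi_R=\chi(\psi/R)$ and $\psi_R=Rk(\psi/R)$ are smooth. Wherever $dd^c\psi\geq-C\kappa$ along the leaves, we have along the leaves
\[d\chi_R\wedge d^c\chi_R\leq\frac{C'}R\,(dd^c\psi_R+C\kappa).\]

For $\psi=\psi_\partial$, integrate against the closed current $T\wedge\kappa^{d-1}$ on $\Xb$. This gives $\int|\nabla\chi_R|^2d|T|=O(1/R)$.

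For $\psi=\psi_S$, first multiply by a test function $\xi\geq0$ on $U$. Stokes' formula gives
\[\int\xi\,|\nabla\chi_R|^2\,d|T|\leq C_\xi\int_{\operatorname{supp}\xi}\frac{1+|\psi_R|}R\,d|T| .\]
This tends to $0$, since $|\psi_R|/R$ is bounded and tends to $0$ on $U^\reg$.

Take for $\chi_i$ the product of a function of the first kind with a function of the second kind whose parameter is sufficiently large.
\end{proof}

\section{Equivariant measures on Grassmannians}\label{s:grass}

Let $\Gr$ be the compact space of real subspaces $W\subset H$ other than $0$ and $H$. For $W\in\Gr$ of dimension $k$, let $w\in\bigwedge^kH$ generate $\bigwedge^kW$. On a flow box, put $u_W=\log\|w\|^2$, where $\|\cdot\|$ is the Hodge norm. This function is well defined up to a constant.

\begin{lemma}\label{l:hodge}
We have $|\nabla u_W|^2\leq C\Delta u_W$, with $C$ depending only on $g$. On no plaque of $U^\reg$ does $\Delta u_W$ vanish identically.
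\end{lemma}

\begin{proof}
Restrict to a holomorphic disc with coordinate $s$. The flat connection on $\bigwedge^kH_\C$ is $D+\theta\,ds+\theta^*d\bar s$. Here $D$ is unitary and preserves the Hodge decomposition, the Higgs field $\theta$ satisfies $D_{\bar s}\theta=0$, and its adjoint $\theta^*$ is also its complex conjugate. Since $w$ is flat and real,
\[\partial_s\|w\|^2=-2\langle\theta w,w\rangle,\qquad
\partial_s\partial_{\bar s}\|w\|^2=2\|\theta w\|^2+2\|\theta^*w\|^2=4\|\theta w\|^2 .\]
At a given point, normalize $\|w\|=1$ and write $\theta w=cw+e$ with $e\perp w$. Then $\partial_su_W=-2c$ and $\partial_s\partial_{\bar s}u_W=4\|e\|^2$.

Let $\mathsf N$ be the self-adjoint operator equal to $(p-q)/2$ on vectors of type $(p,q)$. It satisfies $[\mathsf N,\theta]=-\theta$ and $\|\mathsf N\|\leq g$. As $\theta^*w=\bar cw+\bar e$,
\[-c=\langle\theta w,\mathsf Nw\rangle-\langle\mathsf Nw,\theta^*w\rangle
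=\langle e,\mathsf Nw\rangle-\langle\mathsf Nw,\bar e\rangle .\]
Hence $|c|\leq2g\|e\|$. Summing over an orthonormal basis tangent to the leaf gives the inequality.

Suppose that $\Delta u_W=0$ on a plaque $P$. Then $e=0$ and $c=0$ in all directions tangent to $P$, so $\theta w=\theta^*w=Dw=0$ along $P$. Separating types, each Hodge component $w^{p,q}$ is flat along $P$. The conditions $w^{p,q}\in F^p$ and $\overline{w^{p,q}}\in F^q$ hold on $\tau(P)$, hence on all of $\Lag$ by Proposition \ref{p:good}(2).

Thus all the $\Sp(H)$-translates of $w^{p,q}$ have type $(p,q)$, and $\mathsf N$ acts as a scalar on the representation they span. The operator $\mathsf N$ comes from a non-zero element of the simple Lie algebra $\mathfrak{sp}(H_\C)$, so this representation is trivial. Therefore $W$ is $\Sp(H)$-invariant, which is absurd.
\end{proof}

\begin{definition}
Let $\mu$ be an invariant measure on $U$, and cover $U^\reg$ by countably many flow boxes. An \emph{equivariant family} assigns measurably, to $\mu$-almost every point $b$ of each transversal, a positive measure $\nu_b$ of mass at most $1$ on $\Gr$. We require $\nu_{\gamma b}=\gamma_*\nu_b$ almost everywhere, for every holonomy map $\gamma$, acting on $\Gr$ by its linear part.
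\end{definition}

\begin{proposition}\label{p:grass}
Every equivariant family vanishes almost everywhere.
\end{proposition}

\begin{proof}
On the plaque $P_b$ put
\[\eta=\int\nabla u_W\,d\nu_b(W),\qquad\lambda=\int\Delta u_W\,d\nu_b(W).\]
By equivariance these do not depend on the box, $|T|$-almost everywhere. They are locally bounded, $\lambda$ is the leafwise divergence of $\eta$, and $|\eta|^2\leq C\lambda$ by Lemma \ref{l:hodge}. Using a partition of unity and integrating by parts on the plaques,
\[\int\chi_i^2\lambda\,d|T|=-2\int\chi_i\langle\nabla\chi_i,\eta\rangle\,d|T| .\]
Cauchy--Schwarz gives $\int\chi_i^2\lambda\,d|T|\leq4C\int|\nabla\chi_i|^2d|T|$. By Lemma \ref{l:cutoff} and Fatou's lemma, $\lambda=0$ almost everywhere. So for almost every $b$, and $\nu_b$-almost every $W$, the function $\Delta u_W$ vanishes on $P_b$. Lemma \ref{l:hodge} forces $\nu_b=0$.
\end{proof}

\begin{corollary}\label{c:liouville}
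A bounded $\omega$-psh function $\varphi$ on a dense Zariski open subset of $X$ is constant.
\end{corollary}

\begin{proof}
We may suppose that the open set is a good set $U$. Put $\Theta=\omega^g\wedge\kappa^{d-1}$. The measure $dd^c\varphi\wedge\Theta=(\omega+dd^c\varphi)\wedge\Theta$ is positive, and has mass zero by (P3). So it vanishes, and (P3) gives $\int d\varphi\wedge d^c\varphi\wedge\Theta=0$.

A bounded psh function lies in $W^{1,2}_{\rm loc}$. Hence, in each flow box, $\varphi=\varphi_0\circ\beta$ almost everywhere, with $\varphi_0\in W^{1,2}_{\rm loc}$. Let $\nu_b$ be the Dirac mass at $\ker d\varphi_0(b)$ if $d\varphi_0(b)\neq0$, and zero otherwise. This is an equivariant family for $m$. Thus $d\varphi=0$ almost everywhere, and $\varphi$ is constant.
\end{proof}

\section{Invariant measures and pluripolar sets}\label{s:polar}

In this section we prove the following.

\begin{proposition}\label{p:polar}
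Let $\mu$ be an invariant measure on $U$ without atoms, and $\Sigma\subset U^\reg$ a complex submanifold of dimension $g$ transverse to the foliation. The measure induced by $\mu$ on $\Sigma$ vanishes on the pluripolar subsets of $\Sigma$.
\end{proposition}

\subsection{Measuring flatness}
Let $\mu$ be a finite measure without atoms on a bounded open set $V\subset H$. For $b\in\operatorname{supp}\mu$ and $l\geq1$, put $r_l=2^{-l}$ and $v=(y-b)/r_l$. Let $\pi_l(b)$ be the probability measure proportional to $(1+|v|^2)^{-g-1}d\mu(y)$. We attach to it the quadratic form on $H^*$
\[Q_l(b)(\lambda)=\int\frac{\lambda(v)^2}{1+|v|^2}\,d\pi_l(b),\]
and the law $D_l(b)$ of the line $\R v$, a probability measure on $\PP(H)$. Let $a_l(b)\in[0,1]$ be the least eigenvalue of $Q_l(b)$, and set
\[G_k(b)=1+\sum_{l=1}^ka_l(b).\]

\begin{lemma}\label{l:flat}
Suppose that $V$ is a ball. Let $\Phi$ be a smooth diffeomorphism from a connected neighbourhood of $\overline V$ to an open subset of $\C^g$, and $u\not\equiv-\infty$ a psh function on that subset. Put $\eta=1/(8g)$. For $\mu$-almost every $b$ with $u(\Phi(b))=-\infty$, we have $G_k(b)\leq k^{1-\eta}$ for infinitely many powers $k$ of $2$.
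\end{lemma}

\begin{proof}
After a dilation of $\C^g$, the map $\Phi$ is $1$-Lipschitz on $\overline V$. Choose $l_0$ such that $u$ is defined near all closed balls of radius $r_{l_0}$ centred on $\Phi(\overline V)$. Let $\Lambda(v)=\sum u_{i\bar j}v_i\bar v_j$ be the Levi form of $u$; its coefficients are measures. For $x\in\Phi(\overline V)$ and $l\geq l_0$ put
\[N_l(x)=r_l^{2-2g}\int_{B(x,r_l)}\tr\Lambda .\]
The Lelong--Jensen formula \cite[III.5]{Dem} reads
\begin{equation}\label{e:mono}
N_l(x)-N_{l+1}(x)=\int_{r_{l+1}\leq|\zeta-x|<r_l}|\zeta-x|^{-2g}\,\Lambda(\zeta-x).
\end{equation}
So $N_l(x)$ is non-increasing in $l$, and uniformly bounded. By Jensen's formula, $u(x)=-\infty$ implies $\sum_lN_l(x)=\infty$. By monotonicity we then have $N_k(x)\geq k^{-2}$ for infinitely many powers $k$ of $2$. Put $E_k=\{b:N_k(\Phi(b))\geq k^{-2}\}$. By Markov's inequality and Borel--Cantelli, it suffices to show that
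\begin{equation}\label{e:goal}
\int_{E_k}G_k\,d\mu\leq Ck^{1-2\eta}.
\end{equation}

Fix a large $k$, and define
\[e_l(x)=\frac{r_l^{-2g}}{N_l(x)+k^{-2}}\int_{B(x,r_l)}\Lambda(\zeta-x).\]
Cutting the ball into dyadic shells and using \eqref{e:mono}, we get
\[e_l\leq\sum_{i\geq l}2^{-2g(i-l)}\log\frac{N_i+k^{-2}}{N_{i+1}+k^{-2}} .\]
The logarithms telescope, so
\begin{equation}\label{e:sum}
\sum_{l\geq l_0}e_l(x)\leq C\log k .
\end{equation}

Choose $R=2^I$ between $k^\eta$ and $2k^\eta$. Let $b\in E_k$ and $x=\Phi(b)$. Call $l\in[l_0+I+2,k]$ \emph{steady} if $N_{l-I-2}(x)\leq2N_l(x)$. Since $N_k(x)\geq k^{-2}$, all but $CI\log k$ of the integers $l\leq k$ are steady.

Let $l$ be steady and write $r=r_l$. The Hermitian form $M=\int_{B(x,r)}\Lambda$ has trace $r^{2g-2}N_l(x)$. Hence there is a unit complex linear form $\ell$ with
\[M\geq g^{-1}r^{2g-2}N_l(x)\,|\ell|^2 .\]
Take $y\in V\cap B(b,Rr)$ and $x'=\Phi(y)$. Then $B(x,r)\subset B(x',2Rr)\subset B(x,4Rr)$, so that $N_{l-I-1}(x')\leq CN_l(x)$. Therefore
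\begin{align*}
M(x'-x)&\leq2\int_{B(x,r)}\Lambda(\zeta-x)+2\int_{B(x',2Rr)}\Lambda(\zeta-x')\\
&\leq C(Rr)^{2g}N_l(x)\big(e_l(x)+e_{l-I-1}(x')\big).
\end{align*}
Let $\lambda$ be the unit linear form proportional to $\operatorname{Re}\ell\circ d\Phi_b$. It does not depend on $y$. Taylor's formula gives
\[r^{-2}\lambda(y-b)^2\leq CR^{2g}\big(e_l(x)+e_{l-I-1}(x')\big)+CR^4r^2 .\]
We integrate against $\pi_l(b)$, which is at most $C\mu/\mu(B(b,r))$, and obtain
\begin{multline}\label{e:al}
a_l(b)\leq CR^{2g}e_l(x)+\frac{CR^{2g}}{\mu(B(b,r))}\int_{B(b,Rr)}e_{l-I-1}\circ\Phi\;d\mu\\
+CR^4r^2+\pi_l(b)\{|v|\geq R\}.
\end{multline}

For $R'\geq1$, a ball of radius $R'r$ is covered by $CR'^{2g}$ balls of radius $r/2$. Hence
\[\int_{B(y,R'r)}\frac{d\mu(b)}{\mu(B(b,r))}\leq CR'^{2g}.\]
By Fubini, the $\mu$-integral of the second term of \eqref{e:al} is at most $CR^{4g}\int e_{l-I-1}\circ\Phi\,d\mu$. In the same way, the integral of the last term is at most
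\[C\sum_{i\geq I}2^{-(2g+2)i}\,2^{2gi}\leq CR^{-2}.\]
Sum over $l\leq k$, using \eqref{e:sum}, and the bound $a_l\leq1$ when $l$ is not steady:
\[\int_{E_k}G_k\,d\mu\leq C\big(I\log k+R^{4g}\log k+R^4+kR^{-2}\big).\]
Since $R^{4g}\leq Ck^{1/2}$ and $1-2\eta\geq3/4$, this proves \eqref{e:goal}.
\end{proof}

\subsection{Changing the flow box}
Now let $\mu$ be an invariant measure without atoms. We define the quantities above on the transversal of each flow box. A holonomy map acts on quadratic forms and on lines through its linear part.

\begin{lemma}\label{l:change}
Let $\gamma$ be a holonomy map. For $\mu$-almost every $b$ in its domain there is a constant $C$ such that, for all $l$,
\[Q_l(\gamma b)\leq C\big(\gamma_*Q_l(b)+r_l^2|\cdot|^2\big),\qquad
\gamma_*Q_l(b)\leq C\big(Q_l(\gamma b)+r_l^2|\cdot|^2\big),\]
and, in total variation,
\[\|D_l(\gamma b)-\gamma_*D_l(b)\|\leq C\big(\tr Q_l(b)+r_l^2\big).\]
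In particular, $G_k(\gamma b)/G_k(b)$ stays between two positive constants.
\end{lemma}

\begin{proof}
For almost every $b$ there is $c>0$ with $\mu(B(b,r))\geq cr^{2g}$ for small $r$. So $\pi_l(b)$ gives mass $O(r_l^2)$ to the complement of a fixed neighbourhood of $b$, and likewise at $\gamma b$.

On that neighbourhood $\gamma$ preserves $\mu$. The density of the pull-back of $\pi_l(\gamma b)$ with respect to $\pi_l(b)$ is therefore proportional to
\[\Big(\frac{1+|v|^2}{1+|d\gamma(v)|^2}\Big)^{g+1}.\]
This function lies between two positive constants, which gives the first two inequalities. It is also $1+O\big(|v|^2/(1+|v|^2)\big)$, which gives the third.
\end{proof}

\subsection{Proof of Proposition \ref{p:polar}}
Suppose that the statement is false. Then Lemma \ref{l:flat} applies in some flow box, with $\Phi$ the passage from Betti coordinates to holomorphic coordinates on $\Sigma$. Its conclusion holds on a set $E$ of positive measure. Include this box in a countable cover of $U^\reg$. We construct an equivariant family that is non-zero on $E$, contradicting Proposition \ref{p:grass}.

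\smallskip\noindent\emph{Choice of scales.}
Given integers $M_j\geq j$, define a probability measure $p_j(b)$ on the positive integers, for $b$ in any of the transversals, as follows. First pick $i\in[j,M_j]$ with probability
\[\frac1{Z_j(b)}\;\frac1{i^2}\Big(\frac{2^i}{G_{2^i}(b)}\Big)^{1/j},\]
where $Z_j(b)$ is the normalizing sum. Then pick $l$ uniformly in $[1,2^i]$.

Since $G_{2^i}\leq2^{i+1}$, the mean of $a_l(b)$ under $p_j(b)$ is at most $4/Z_j(b)$. For $b\in E$ and fixed $j$, Lemma \ref{l:flat} shows that $Z_j(b)\to\infty$ as $M_j\to\infty$. We can thus choose the $M_j$ so that
\begin{itemize}
\item[(i)] the mean of $a_l(b)$ under $p_j(b)$ tends to $0$ in $L^1(E,\mu)$.
\end{itemize}
Moreover:
\begin{itemize}
\item[(ii)] the $p_j(b)$-measure of any finite set tends to $0$;
\item[(iii)] $\|p_j(\gamma b)-p_j(b)\|\to0$ almost everywhere, for each holonomy map $\gamma$.
\end{itemize}
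For (iii), note that by Lemma \ref{l:change} the weights at $b$ and at $\gamma b$ have ratio between $C^{-2/j}$ and $C^{2/j}$.

\smallskip\noindent\emph{Passage to the limit.}
Let $\mathcal K$ be the compact metrizable space of pairs $(Q,D)$, where $Q\geq0$ is a quadratic form of trace at most $1$ and $D$ is a probability measure on $\PP(H)$. Let $\mathbf P_b^j$ be the law of $(Q_l(b),D_l(b))$ under $p_j(b)$.

Apply weak compactness and Mazur's lemma to the countably many bounded functions $b\mapsto\int h\,d\mathbf P_b^j$, where $h$ runs through a dense sequence of $C(\mathcal K)$. After replacing $p_j$ by convex combinations of the $p_{j'}$, $j'\geq j$, with coefficients independent of $b$ and of the box, we may assume that $\mathbf P^j_b$ converges to a probability measure $\mathbf P_b$ for almost every $b$. Properties (i)--(iii) are preserved.

To $(Q,D)\in\mathcal K$ attach a measure $\nu(Q,D)$ on $\Gr$:
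\begin{itemize}
\item the measure $D$, if $Q=0$;
\item the Dirac mass at the annihilator of $\ker Q$, if $0<\operatorname{rank}Q<2g$;
\item zero, if $Q$ is non-degenerate.
\end{itemize}
Put $\nu_b=\int\nu(Q,D)\,d\mathbf P_b$. By (i), $\nu_b$ has mass $1$ for almost every $b\in E$.

\smallskip\noindent\emph{Equivariance.}
Fix $\gamma$ and a typical $b$. Take a limit point of the joint laws of $(Q_l(b),D_l(b))$ and $(Q_l(\gamma b),D_l(\gamma b))$ under $p_j(b)$. By (iii), its marginals are $\mathbf P_b$ and $\mathbf P_{\gamma b}$. By (ii) and Lemma \ref{l:change}, it is carried by pairs $(Q,D),(Q',D')$ with
\[C^{-1}\gamma_*Q\leq Q'\leq C\gamma_*Q,\qquad\|D'-\gamma_*D\|\leq C\tr Q .\]
For such pairs $\nu(Q',D')=\gamma_*\nu(Q,D)$. Hence $\nu_{\gamma b}=\gamma_*\nu_b$. \qed

\section{The variational argument}\label{s:var}

In this section $d=1$. The set $U$ can be any dense Zariski open subset of $X$; it need not be good. We fix a morphism $t:\Xb\to\PP^1$ and a flow box $B$. We assume that $(\beta,t)$ is a chart near $\overline B$, and identifies $B$ with $V\times\{|t|<1\}$.

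Let $\rho$ be the pull-back by $t$ of a smooth rotation invariant probability form supported in $\{1/2<|t|<1\}$. Put $M=\int_U\rho\wedge\omega^g$, so that $0<M<\infty$.

Given $f\in C_c^\infty(V)$, let $\tilde f$ be equal to $f\circ\beta$ on $B$, and to zero on the rest of $U\cap\{|t|<1\}$. This function is smooth. The form $\omega+dd^c|t|^2$ is positive definite on $\overline B$. So for small $\delta>0$ the function $\delta\tilde f+|t|^2$ is $\omega$-psh and $|\delta f|\leq1$. For small $r>0$ put
\[b_r=\delta\tilde f+|t|^2+4\,\frac{\log(r/|t|)}{\log(1/r)} .\]
It is $\omega$-psh on $U\cap\{0<|t|<1\}$.

\subsection{Extremal functions}

\begin{proposition}\label{p:extremal}
There are $\omega$-psh functions $\varphi_r$ on $U\setminus\{t=0\}$, equal to $b_r$ on $\{0<|t|<r\}$, and with values in $[-1,3]$ on $\{|t|\geq r/2\}$, such that the following hold.
\begin{enumerate}
\item Along a sequence $r\to0$, the $\varphi_r$ converge in $L^1_{\rm loc}$ to a constant $c$ with
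\[cM\geq\delta\int f\,dm-C\delta^2 ,\]
where $C$ does not depend on $\delta$.
\item Let $T$ be a closed positive current of bidimension $(1,1)$ on $\Xb$, with $T\wedge\omega=0$ on $U$, and equal to $\int[P_b]\,d\mu(b)$ on $B$. Then
\[\int_U\varphi_r\,\rho\wedge T\leq\delta\int f\,d\mu+r^2\int_U\rho\wedge T .\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction.} Consider the $\omega$-psh functions $v$ on $U\setminus\{t=0\}$ that are equal to $b_r$ on $\{0<|t|\leq r\}$ and bounded above on $\{|t|\geq r\}$. Since $b_r<-1$ near $|t|=1$, the function $\max(b_r,-1)$, extended by $-1$, is one of them.

Any such $v$ is less than $2$ near $\{|t|=r\}$. So the function equal to $\max(v,2)$ on $\{|t|>r\}$ and to $2$ elsewhere is bounded and $\omega$-psh on $U$. It is constant by Corollary \ref{c:liouville}. Hence $v\leq2$ on $\{|t|\geq r\}$.

Let $\varphi_r$ be the upper semicontinuous regularization of the supremum of all these $v$. It has the stated values and bounds. The balayage argument of \cite{BT} gives
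\begin{equation}\label{e:MA}
(\omega+dd^c\varphi_r)^{g+1}=0\quad\text{on }U\cap\{|t|>r\}.
\end{equation}

In $\{|t|<r/2\}$, replace the term $\log(r/|t|)$ by a smooth function of $t$. We obtain a bounded function $\varphi$ on $U$ that is $\vartheta$-psh, where $\vartheta-\omega$ is the pull-back of a smooth semipositive form supported in $\{|t|\leq r/2\}$. In particular $\varphi$ is tame. Write $\vartheta_\varphi=\vartheta+dd^c\varphi$.

For $r/2<r'<r$, let $\rho'$ be a form like $\rho$, but supported in $\{r'<|t|<r\}$. Let $h$ be the smooth radial function of $t$ that vanishes near $0$ and satisfies $dd^ch=\rho'-\rho$. It is non-negative, vanishes on $\{|t|\leq r'\}$, and is at most $\log(r/r')$ on $\{|t|\leq r\}$. All integrals below are over $U$.

\smallskip\noindent\emph{Proof of (2).} By (P3), $\int\rho'\wedge T=\int\rho\wedge T$, and
\[\int\varphi\,(\rho'-\rho)\wedge T=\int h\,dd^c\varphi\wedge T=\int h\,\vartheta_\varphi\wedge T\geq0 .\]
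On the support of $\rho'$ we have $\varphi=b_r$, and $\int\tilde f\rho'\wedge T=\int f\,d\mu$. Letting $r'\to r$ gives (2).

\smallskip\noindent\emph{Proof of (1).} The current $\Theta=\sum_{i=0}^g\vartheta_\varphi^i\wedge\vartheta^{g-i}$ extends to a closed positive current on $\Xb$, by (P1) and (P2). It satisfies $dd^c\varphi\wedge\Theta=\vartheta_\varphi^{g+1}-\vartheta^{g+1}$, and $\vartheta^{g+1}=0$ on the support of $h$. By (P3) and \eqref{e:MA},
\begin{equation}\label{e:harm}
\int\varphi\,(\rho'-\rho)\wedge\Theta=\int h\,\vartheta_\varphi^{g+1}\leq\log(r/r')\int\vartheta_\varphi^{g+1}.
\end{equation}
The right side tends to $0$ as $r'\to r$.

On the support of $\rho'$, the difference $\varphi-\delta\tilde f$ is a non-negative function of $t$. Its $dd^c$ is killed by $\rho'$. Hence
\begin{align}\label{e:inner}
\int\varphi\,\rho'\wedge\Theta&\geq\delta\sum_{i=0}^g\int\tilde f\,\rho'\wedge(\omega+\delta\,dd^c\tilde f)^i\wedge\omega^{g-i}\\
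&\geq(g+1)\Big(\delta\int f\,dm-C\delta^2\Big),\notag
\end{align}
where $C$ depends only on $f$ and on the box.

On the other hand, for $1\leq i\leq g$, (P3) gives
\[\int\varphi\,dd^c\varphi\wedge\rho\wedge\vartheta_\varphi^{i-1}\wedge\vartheta^{g-i}\leq0 .\]
So $\int\varphi\,\rho\wedge\vartheta_\varphi^i\wedge\vartheta^{g-i}$ is non-increasing in $i$, and
\begin{equation}\label{e:outer}
\int\varphi\,\rho\wedge\Theta\leq(g+1)\int\varphi\,\rho\wedge\omega^g .
\end{equation}
Together, \eqref{e:harm}, \eqref{e:inner} and \eqref{e:outer} yield
\[\int\varphi_r\,\rho\wedge\omega^g\geq\delta\int f\,dm-C\delta^2 .\]

Along a sequence $r\to0$, the $\varphi_r$ converge in $L^1_{\rm loc}$, and almost everywhere, to a bounded $\omega$-psh function on $U\setminus\{t=0\}$. It is a constant $c$ by Corollary \ref{c:liouville}. Dominated convergence gives (1).
\end{proof}

\subsection{Two consequences}

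\begin{corollary}\label{c:lebesgue}
Let $T$ and $\mu$ be as in Proposition \ref{p:extremal}(2). If $\rho\wedge T$ vanishes on the pluripolar subsets of $U$, then $\mu$ is a multiple of $m$ on $V$.
\end{corollary}

\begin{proof}
We claim that $\varphi_r\to c$ weakly in $L^2(U,\rho\wedge T)$. The argument is Cegrell's \cite{Ceg}. By Mazur's lemma, any weak limit is the $\rho\wedge T$-almost everywhere limit of convex combinations of the $\varphi_r$ with $r\to0$. These combinations are $\omega$-psh and tend to $c$ in $L^1_{\rm loc}$. By (P4) their upper limit is $c$ outside a pluripolar set. This proves the claim.

Put $M_T=\int_U\rho\wedge T$. Proposition \ref{p:extremal} now gives
\[\delta\int f\,d\mu\;\geq\;cM_T\;\geq\;\frac{M_T}M\Big(\delta\int f\,dm-C\delta^2\Big).\]
Divide by $\delta$ and let $\delta\to0$. Applying the result to $f$ and to $-f$, we find $\mu=(M_T/M)\,m$.
\end{proof}

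\begin{corollary}\label{c:thin}
A closed subset $K\subset U^\reg$ that is a union of leaves and does not meet $B$ is pluripolar.
\end{corollary}

\begin{proof}
Let $\kappa_0$ be a K\"ahler form on $\PP^1$. Write the extension of $\omega+t^*\kappa_0$ to $\Xb$ as $\theta_0+dd^cu$. Its non-pluripolar mass is $(g+1)\int_U\omega^g\wedge t^*\kappa_0>0$. Take $v\leq u$ as in (P5). Let $\Psi$ be the sum of $v-u$, a small multiple of $\psi_\partial$, and the pull-back of a potential of $\kappa_0$ on $\PP^1\setminus\{0\}$. On $U\setminus\{t=0\}$ we have $\omega+dd^c\Psi\geq c'\kappa$ with $c'>0$. In each region $\{|t|\geq r/2\}$, the function $\Psi$ is bounded above and tends to $-\infty$ at $\Xb\setminus U$.

Choose $f$ and $\delta$ so that the constant $c$ of Proposition \ref{p:extremal} is positive. As $\tilde f$ vanishes on $K$, the function $\varphi_r$ is equal on $K\cap\{|t|=r/2\}$ to a constant $\epsilon_r$, and $\epsilon_r\to0$. We claim that
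\begin{equation}\label{e:maxp}
\varphi_r\leq\epsilon_r\quad\text{on }K\cap\{|t|>r/2\}\cap\{\Psi>-\infty\}.
\end{equation}

Otherwise $\varphi_r(x_0)>a>\epsilon_r$ at a point $x_0$ of this set. For small $\epsilon>0$, the function $\varphi_r+\epsilon\Psi$ exceeds $a$ at $x_0$ and is less than $a$ on $K\cap\{|t|=r/2\}$. The set
\[\{|t|\geq r/2\}\cap\{\varphi_r+\epsilon\Psi\geq a\}\]
is compact in $U$. For small $\epsilon'>0$, the function $\varphi_r+\epsilon\Psi+\epsilon'\psi_S$ is strictly subharmonic along the leaves near this compact set, and still exceeds $a$ at $x_0$. It is upper semicontinuous and equal to $-\infty$ on $U\setminus U^\reg$. It therefore attains a finite maximum on $K\cap\{|t|\geq r/2\}$, at a point of the compact set where $|t|>r/2$. This contradicts the maximum principle on the leaf of that point, and proves \eqref{e:maxp}.

Hence $K$ is contained in $\{t=0\}\cup\{\Psi=-\infty\}\cup\{\limsup\varphi_r<c\}$, which is pluripolar by (P4).
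\end{proof}

\section{Proofs of the main theorems}

Let $U$ be a good open set. We first explain the reduction to $d=1$ near a point $x\in U^\reg$. Embed $U$ in a projective space, and take general linear projections $q$ to $\PP^{d-1}$ and $t$ to $\PP^1$. Shrink $U$ to a Zariski neighbourhood of $x$ and change $\Xb$, so that $q$ and $t$ become morphisms on $\Xb$. After an affine change of $t$, the map $(\beta,q,t)$ is a chart near the closure of a flow box $V\times V'\times\{|t|<1\}$ around $x$.

For general $s$, the fiber $\Xb_s=q^{-1}(s)$ is smooth and connected of dimension $g+1$. Put $U_s=U\cap\Xb_s$. The map $\pi_1(U_s)\to\pi_1(U)$ is onto by the Zariski--Lefschetz theorem. So conditions (a) and (b) hold on $U_s$, by Lemma \ref{l:affine}. The tangent space of $U_s$ at a general point is a general subspace, so (c) holds as well. Thus Section \ref{s:var} applies to $U_s$, for general $s\in V'$.

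\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:closed}, the atomic part of an invariant measure is $\sum c_i\delta_{L_i}$ with $L_i$ algebraic. We may therefore suppose that $\mu$ has no atoms.

Fix $x$, $q$ and $t$ as above, and let $T_s$ be the slices of $T$ by $q$. For almost every $s$, the slice is a closed positive current on $\Xb_s$, with $T_s\wedge\omega=0$ on $U_s$. For a volume form $\Omega$ on $\PP^{d-1}$, the measure $\rho\wedge T\wedge q^*\Omega$ is carried by the open subset of $U^\reg$ where $(\beta,q,t)$ is a local chart. The same then holds for $\rho\wedge T_s$, for almost every $s$.

In such a chart, $\rho\wedge T_s$ is the product of $\mu$ with a smooth measure in $t$. A pluripolar subset of $U_s$ meets almost every transversal $\{t=\text{constant}\}$ in a pluripolar set. By Proposition \ref{p:polar}, $\rho\wedge T_s$ vanishes on pluripolar sets. Corollary \ref{c:lebesgue} gives $\mu=c\,m$ on $V$. The constant does not depend on $x$, because $U^\reg$ is connected.

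Finally let $\sigma\in A(X)$. A component of a torsion locus that meets $U^\reg$ does so in an algebraic leaf. Conversely, let $L$ be an algebraic leaf. In an integral basis, the monodromy along $L$ acts by integral affine maps that fix the value of $\beta$. Their linear parts have no common non-zero fixed vector, since its span would give an equivariant family for $\delta_L$. So $\beta$ is the unique solution of a rational linear system, and $\sigma$ is torsion on $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ergodic}]
The restriction of $m$ to a measurable union of leaves is an invariant measure without atoms. So it is a multiple of $m$, which is ergodicity. In particular, almost every leaf meets each member of a countable basis of open sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limits}]
Let $\mu_j=\delta_{L_j}/\vol(\delta_{L_j})$ converge to $\mu$. Then $\mu$ is an invariant measure of volume at most $1$. By Theorem \ref{t:main}, it suffices to exclude an atom along a leaf $L$.

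Fix a countable cover by flow boxes, and consider the countably many points $b$ of their transversals that correspond to plaques of $L$. For large $j$ we have $\mu_j(\{b\})=0$. Choose $s_j\to0$ so slowly that, for every such $b$, both $\mu_j(B(b,s_j^2))$ and $\mu_j(B(b,s_j^{1/2}))$ tend to $\mu(\{b\})>0$.

Let $\nu_b^j$ be the law of the line $\R(y-b)$ for the normalized restriction of $\mu_j$ to $B(b,s_j)$. For a holonomy map $\gamma$ and large $j$, the set $\gamma B(b,s_j)$ lies between $B(\gamma b,s_j^2)$ and $B(\gamma b,s_j^{1/2})$. Hence $\|\nu^j_{\gamma b}-\gamma_*\nu_b^j\|\to0$. A diagonal limit is an equivariant family of probability measures for $\delta_L$. This contradicts Proposition \ref{p:grass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dense}]
It suffices to consider the union $K$ of the leaves that miss a given non-empty open set. It is closed in $U^\reg$. For $d=1$, apply Corollary \ref{c:thin} to a box in that open set.

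In general, $K$ has measure zero by Corollary \ref{c:ergodic}. In a box as above, it is of the form $K_V\times V'\times\{|t|<1\}$. For general $s$, the set $K\cap U_s^\reg$ is a proper closed union of leaves, so it is pluripolar by the case $d=1$. A pluripolar subset of a complex manifold of dimension $g+1$ has Hausdorff dimension at most $2g$. Thus $\dim K_V\leq2g-2$, and $\dim K\leq2n-2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curves}]
Let $\varpi$ be the form with real periods attached to $(C,x_1,\dots,x_k)$. For every holomorphic form $\xi$, the bilinear relations give
\[\sum_{j=1}^g\Big(\int_{a_j}\xi\int_{b_j}\varpi-\int_{b_j}\xi\int_{a_j}\varpi\Big)=\sum_{i=1}^k\alpha_i\int_{x_0}^{x_i}\xi .\]
Up to order and sign, the periods of $\varpi$ are thus the Betti coordinates of $\sigma=\sum\alpha_i(x_i-x_k)$ in the Jacobian. So the two foliations coincide.

Conditions (a) and (b) hold over $\mathcal M_{g,k}$; for (b), note that $\beta$ varies when the points move on a fixed curve. Under either hypothesis, the Jacobians vary over $X$. By Lemmas \ref{l:affine} and \ref{l:generic}, conditions (a) and (b) hold over $X$. Condition (c) follows from Torelli's theorem and, for $k=2$, from the fact that $(x_1,x_2)\mapsto x_1-x_2$ has finite fibers off the diagonal.
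\end{proof}

\section{Appendix: existence of good open sets}

We prove Proposition \ref{p:good}.

\subsection{The complexified foliation}
The $1$-motive defined by the sections $\sigma_1,\dots,\sigma_k$ gives an admissible variation of mixed Hodge structure $\mathbb V$ on $X$ \cite[\S10]{Del}. It is an extension of the constant variation $\Z^k$ by $H_1(A_x,\Z)$. Its connection and its Hodge filtration are algebraic.

The vectors of $\mathbb V\otimes\mathcal O_X$ lying over $\alpha\in\C^k$ form an algebraic flat affine bundle $\mathcal E\to X$, with structure group
\[G=\Sp(H_\C)\ltimes H_\C .\]
Let $Y=\mathcal E\cap F^0$. In a flat local trivialization, with fiber coordinate $p=(p_1,p_2)\in H_\C$,
\[Y=\{(x,p):z(x)=p_1+\tau(x)p_2\}.\]
It is smooth and irreducible of dimension $n+g$. For $X=\mathcal M_{g,2}$ it is, up to normalization, the space of forms with two simple poles of \cite{CD}.

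Let $S\subset Y$ be the critical locus of $p$. It is algebraic, being the locus where $Y$ is not transverse to the connection. It is also the locus where $dz-d\tau\,p_2$ is not onto. Hence the section $\iota(x)=(x,\beta(x))$ satisfies $\iota^{-1}(S)=X\setminus X^\reg$. It is clearly holomorphic on the fibers of $\beta$.

\subsection{Monodromy}

\begin{lemma}\label{l:affine}
Conditions (a) and (b) hold if and only if the monodromy of $\mathcal E$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
If $\sigma=0$, the monodromy has a fixed point. So density implies (a) and (b).

Conversely, assume (a). The Zariski closure of the monodromy meets $H_\C$ in $0$ or in $H_\C$. In the first case it is semisimple, so it has a fixed point. Then $\sigma$ is killed by the real extension of the boundary map $A(X)\to H^1(X,H_1(A_x,\Z))$.

This map is injective. Indeed, a section in its kernel has a global logarithm, so it is divisible in $A(X)$ by every integer; and $A(X)$ is finitely generated by the Lang--N\'eron theorem. Hence the first case forces $\sigma=0$.
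\end{proof}

The Hodge generic points of $\mathbb V$ form the complement of a countable union of proper analytic subsets. We use Andr\'e's theorem \cite[Theorem 1]{And}: the connected algebraic monodromy group of an admissible variation is a normal subgroup of the derived Mumford--Tate group at a Hodge generic point.

\begin{lemma}\label{l:generic}
Assume (a) and (b). Let $W\subset X$ be an irreducible subvariety through a Hodge generic point $x$, on which $\tau$ is not locally constant. Then the monodromy of $\mathcal E$ over the smooth part of $W$ is Zariski dense in $G$.
\end{lemma}

\begin{proof}
A preimage of $x$ in a resolution of $W$ is Hodge generic there. By Andr\'e's theorem, applied to $X$ and to this resolution, the connected monodromy group of $W$ is normal in that of $X$. Its image in $G$ is therefore normal. Its linear part is non-trivial, since $A$ is not isotrivial over $W$. The only connected normal subgroup of $G$ with non-trivial linear part is $G$.
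\end{proof}

\subsection{Functional transcendence}
We use the following form of the Ax--Schanuel theorem \cite[Theorem A]{BCFN}. Let $\mathcal P\to X$ be a principal $G$-bundle with an algebraic flat connection whose Galois group is $G$. Suppose that no proper Lie subalgebra of $\mathfrak g$ is Zariski dense. If an irreducible analytic subset $\widehat\Gamma$ of a horizontal leaf has Zariski closure of dimension less than $\dim\widehat\Gamma+\dim G$, then its projection lies in a subvariety of $X$ over which the Galois group is smaller than $G$.

We apply this to the bundle $\mathcal P$ of affine symplectic frames $\phi:H_\C\to\mathcal E_x$. The Galois group always contains the monodromy group. The hypothesis on $\mathfrak g$ holds, since a Zariski dense subalgebra contains $[\mathfrak g,\mathfrak g]=\mathfrak g$.

Call $x\in X$ \emph{generic} if it is Hodge generic and $(\tau,z)$ has rank greater than $g$ at $x$. Generic points are dense.

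\begin{lemma}\label{l:AS}
Let $y=(x,p)\in Y$ with $x$ generic. Let $\Gamma$ be an irreducible germ at $y$, of dimension at least $d$, on which $p$ is constant. Then $\dim\Gamma=d$, the germ $\Gamma$ is Zariski dense in $Y$, and $\tau(\Gamma)$ is Zariski dense in $\Lag$.
\end{lemma}

\begin{proof}
If $\tau$ were constant on $\Gamma$, so would be $z=p_1+\tau p_2$. This is impossible, since the fiber of $(\tau,z)$ at $x$ has dimension less than $d$. By Lemma \ref{l:generic}, the Galois group is $G$ over every irreducible subvariety containing the projection of $\Gamma$.

The flat trivialization lifts $\Gamma$ to a horizontal germ $\widehat\Gamma$ in
\[\mathcal P_p=\{\phi\in\mathcal P:\phi(p)\in Y\}.\]
This is a principal $\Sp(H_\C)$-bundle over $Y$. So it is irreducible, of dimension $d+\dim G$. By the Ax--Schanuel theorem, $\dim\Gamma=d$ and $\widehat\Gamma$ is Zariski dense in $\mathcal P_p$. Finally, $\mathcal P_p$ maps algebraically onto $Y$, and also onto $\Lag$, by reading the Hodge filtration in the frame $\phi$.
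\end{proof}

\begin{proof}[Proof of Proposition \ref{p:good}]
All components of the fibers of $p$ have dimension at least $d$. By Lemma \ref{l:AS} some have dimension exactly $d$, so $S\neq Y$.

Partition $S$ into finitely many smooth locally closed subvarieties, on each of which $dp$ has constant rank. Let $Z_1$ be the union of those on which the fibers of $p$ have dimension at least $d$. Through each point of $Z_1$ passes a germ of dimension at least $d$, contained in $S$ and in a fiber of $p$.

On $Y\setminus S$, the fibers of $p$ form an algebraic foliation. The embedding of $\Lag$ by $\mathcal O(N_0)$ defines an algebraic line subbundle of the flat bundle with fiber $H^0(\Lag,\mathcal O(N_0))^*$. Let $Z_2\subset Y\setminus S$ be the Zariski closed set where this subbundle and all its iterated covariant derivatives along the foliation fail to span the fiber. By analyticity, $y\in Z_2$ exactly when a non-zero section of $\mathcal O(N_0)$ vanishes on the image by $\tau$ of the local leaf of $y$.

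By Lemma \ref{l:AS}, the projection of $Z_1\cup Z_2$ to $X$ contains no generic point. It is constructible, so it is not Zariski dense. Let $U$ be the complement of its Zariski closure. Property (2) holds by the definition of $Z_2$.

Let $P$ be an irreducible component of a local fiber of $\beta$ in $U$. It is cut out by $g$ holomorphic equations, so $\dim P\geq d$. If $\iota(P)\subset S$, then some stratum of $S$ contains a non-empty open part of $\iota(P)$. That stratum lies in $Z_1$, contrary to the choice of $U$. Hence $P$ meets $U^\reg$, and has dimension $d$. This is property (1).
\end{proof}

\end{document}
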